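# Chow's moving lemma for one-cycles on nonprojective varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Chow's moving lemma, with integer coefficients, for one-cycles on an arbitrary smooth complex variety or separated algebraic space. Quasi-projectivity is not assumed. Without it, the lemma fails for cycles of every dimension from $2$ to $n-1$. The same construction shows that, in a Moishezon manifold, any finite set outside a closed subset of codimension two lies on an irreducible compact curve missing that subset. This contains a conjecture of Kollár.

## 1. Introduction

Let $X$ be a smooth complex variety of dimension $n$, and let $Z_1,\dots,Z_m$ be closed subvarieties. If $X$ is quasi-projective, Chow's moving lemma ([Ch], [Ro]) says, for every $k$:

$(1_k)$ every $k$-cycle on $X$ is rationally equivalent to a cycle whose components meet all the $Z_i$ properly.

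If $X$ is projective and $Z\subset X$ is closed of codimension at least two, Bertini's theorem gives an effective companion of $(1_1)$:

$(2)$ every finite subset of $X\setminus Z$ lies on an irreducible complete curve disjoint from $Z$.

Both proofs depend on a projective embedding. The later moving lemmas for one-cycles in [SS], [GLL1] and [GLL2] allow more general bases, but still assume quasi-projectivity, or that finite sets lie in affine open subsets.

A smooth proper algebraic space may have no nontrivial base-point-free linear system. Kollár conjectured that such a space, of dimension at least two, never has a point through which all curves pass [Ko02, §5]. He refers to [Ko91, 5.2.6] for dimension at most three, and constructs curves avoiding $Z$ when $X$ is rational.

We prove $(1_1)$ for every smooth separated algebraic space of finite type over $\mathbb C$, and $(2)$ for every smooth proper one. We also show that $(1_k)$ can fail on smooth complete varieties whenever $2\le k\le n-1$.

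The method is to place a multiple of a given curve on a fibred surface. The surface meets $Z$ only in isolated points near the curve, and its general fibre misses $Z$. The curve can then be moved by a linear system on the surface. The multiple can be chosen prime to any given prime number.

Several ingredients are borrowed. The minimal model program has been applied to projective models of Moishezon spaces in [BCHM] and [VP]. The model of a fibration chosen in §2 is of the kind Campana calls neat [Ca]. The approximation in §3 uses Newton's method as in [El], and the comb in Lemma 3.5 is Kollár's construction [Ko99].

In §2 we choose a suitable model of the rationally connected quotient. In §3 we construct the surface. In §4 we deduce $(1_1)$ and $(2)$, and give the counterexamples.

A *space* means an irreducible separated algebraic space of finite type, over $\mathbb C$ unless stated otherwise. Smooth proper spaces are the same as Moishezon manifolds [Ar2]. They become projective after finitely many blow-ups with smooth centres [Mo]. A smooth proper space over an algebraically closed field is *rationally connected* if a smooth projective birational model is.

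## 2. The rationally connected quotient and subsets of codimension two

In this section and the next, $X$ is a smooth proper space of dimension $n\ge2$, and $Z\subset X$ is closed of codimension at least two.

**Theorem 2.1.** *There are a normal projective variety $V$ and a dominant rational map $f:X\dashrightarrow V$ with the following properties.*

(a) *The map $f$ restricts to a smooth proper morphism $X^0\to V^0$ between dense open subsets. Its geometric fibres are rationally connected and meet $Z$ in codimension at least two.*

(b) *There are a closed subset $W\subset V$ of codimension at least two and an open subset $X^\flat\subset X\setminus Z$ on which $f$ is a flat morphism with image $V\setminus W$.*

We first fix a model. Take a smooth projective modification $X_1\to X$ on which the maximal rationally connected fibration is a morphism $X_1\to Y_1$ [Ko96, IV.5]. By flattening [RG], there is a smooth projective modification $Y\to Y_1$ over which the main component of $X_1\times_{Y_1}Y$ is flat. Resolving this component gives morphisms
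$$X\xleftarrow{\ \pi\ }\tilde X\xrightarrow{\ h\ }Y$$
with $\tilde X$ smooth and projective. By flatness,

$(*)$ a prime divisor of $\tilde X$ whose image in $Y$ has codimension at least two is $\pi$-exceptional.

The variety $Y$ is not uniruled [GHS], so $K_Y$ is pseudo-effective [BDPP].

Let $D_1,\dots,D_s$ be the prime divisors of $Y$ for which every component of the inverse image under $h$ is $\pi$-exceptional. Put $D=\sum D_i$.

**Lemma 2.2.** *There is a birational map $\varphi:Y\dashrightarrow V$ to a normal projective variety such that $\varphi$ contracts every $D_i$ and $\varphi^{-1}$ contracts no divisor.*

*Proof.* We may assume $D\ne0$. Put $r=\dim Y$. By [GHS], $h$ has a section over a general complete intersection curve of $Y$. Hence $h^*D_i$ has a component $E_i$ of multiplicity one dominating $D_i$. The morphism $h$ is smooth at the generic point of $E_i$.

Let $H$ be an effective ample divisor on $Y$ containing no $D_i$. The divisor $H_X=\pi_*h^*H$ is Cartier, because $X$ is smooth. Let $a_i$ be the coefficient of $E_i$ in $\pi^*H_X$. Choose small positive rational numbers $c,\varepsilon$ such that $\varepsilon a_i<c$ for all $i$ and $(Y,\Delta)$ is klt, where $\Delta=cD+\varepsilon H$. The divisor $K_Y+\Delta$ is big.

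For divisible $m$, a nonzero section of $m(K_Y+\Delta)$ is a rational $m$-canonical form $\omega$ with $\operatorname{div}\omega+m\Delta\ge0$. Regard $h^*\omega$ as a rational tensor on $X$. Since $h^*D$ is $\pi$-exceptional, it is a regular section of
$$(\Omega^r_X)^{\otimes m}(m\varepsilon H_X)$$
outside codimension two. This sheaf is locally free, so the section is regular everywhere. Pulling it back to $\tilde X$ gives
$$\operatorname{ord}_{D_i}\omega=\operatorname{ord}_{E_i}h^*\omega\ge-m\varepsilon a_i .$$
Thus $D_i$ has coefficient at least $m(c-\varepsilon a_i)>0$ in $\operatorname{div}\omega+m\Delta$. It therefore lies in the stable base locus of $K_Y+\Delta$.

By [BCHM, Theorem 1.2], a projective klt pair with $K_Y+\Delta$ big has a log canonical model $\varphi:Y\dashrightarrow V$. The inverse of $\varphi$ contracts no divisor. The divisor $K_V+\varphi_*\Delta$ is ample, and its multiples have the same sections as those of $K_Y+\Delta$. Hence $\varphi$ contracts every divisor in the stable base locus. $\square$

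*Proof of Theorem 2.1.* Put $f=\varphi\circ h\circ\pi^{-1}$.

(a) We use the classical relation between indeterminacy and rational curves; compare [IM, Theorem 3.4]. Let $\Gamma\subset X\times Y$ be the closure of the graph of $h\circ\pi^{-1}$. This map is resolved by blow-ups with smooth centres, so the fibres of $\Gamma\to X$ are connected by chains of rational curves. The union of the positive-dimensional fibres is closed. Its image in $Y$ is closed and covered by rational curves, so it is not all of $Y$.

Over the complement of this image, $\Gamma\to X$ is an open immersion by Zariski's Main Theorem. This gives an open subset of $X$ which is proper over an open subset of $Y$. Shrinking the latter, we obtain (a).

(b) Remove from $\tilde X$ the exceptional locus of $\pi$, the set $\pi^{-1}(Z)$, and the non-flat locus of $h$. What remains is an open subset $X^*$ of $X\setminus Z$. By $(*)$, the open set $h(X^*)$ contains the generic point of every prime divisor of $Y$ other than the $D_i$.

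By Lemma 2.2, $\varphi^{-1}$ therefore restricts to an open immersion $V\setminus W\to h(X^*)$, for some closed $W$ of codimension at least two. Let $X^\flat$ be the inverse image of $V\setminus W$ in $X^*$. $\square$

Since $X^0\to V^0$ is proper, every point of $X^\flat$ over $V^0$ belongs to $X^0$.

For the fibres of $f$ we need a standard fact; compare [Ko02, §5].

**Lemma 2.3.** *Let $T$ be a smooth proper rationally connected space of positive dimension over an algebraically closed field of characteristic zero. Let $Z_T\subset T$ be closed of codimension at least two. Then every finite set of closed points of $T\setminus Z_T$ lies in the image of a morphism $c:\mathbb P^1\to T\setminus Z_T$ such that the pull-back $c^*\Theta_T$ of the tangent bundle is ample.*

*Proof.* On a projective resolution there is a very free rational curve through any finite set [Ko96, IV.3.9]. Choose one through lifts of the given points and through a point where the resolution is an isomorphism. Let $c$ be the induced map to $T$. Then $c^*\Theta_T$ contains an ample subsheaf of full rank, so it is ample.

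Compose $c$ with a self-map of $\mathbb P^1$ of large degree, and choose one preimage $t_i$ of each given point. Now $c^*\Theta_T(-\sum t_i)$ is globally generated. Hence the evaluation map on the space of deformations fixing the $c(t_i)$ is smooth away from the $t_i$. A general such deformation misses $Z_T$. $\square$

## 3. Thickenings of a curve and rational curves

Put $r=\dim V$ and choose a finite surjective morphism $\rho:V\to\mathbb P^r$. Let $X^1\subset X^0\setminus Z$ be any dense open subset on which $\rho\circ f$ is smooth and takes no value in $\rho(W)$.

Fix a smooth connected projective curve $\bar C$ and a morphism $\gamma:\bar C\to X$ whose image meets $X^1$. Fix also a nonempty finite set $\Sigma\subset\bar C$ containing $\gamma^{-1}(Z)$. Let $B$ be the semi-local ring of $\bar C$ at $\Sigma$.

The set $\gamma(\Sigma)$ need not lie in an affine open subset of $X$. The following lemma provides a substitute.

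**Lemma 3.1.** *There are an affine open subset $C\subset \bar C$ containing $\Sigma$, an affine variety $U$ with an étale morphism $U\to C\times\mathbb A^n$ which is an isomorphism over $C\times0$, and a smooth morphism $e:U\to X$ restricting to $\gamma$ on $C$.*

*Proof.* Choose $C$ so that $\gamma^*\Theta_X$ is trivial on it. A trivialization extends $\gamma$ to the first infinitesimal neighbourhood of $C\times0$ in $C\times\mathbb A^n$. Since $C$ is affine and $X$ is smooth, this map extends compatibly to all infinitesimal neighbourhoods.

For an $I$-adically complete ring $R$, one has $X(R)=\varprojlim X(R/I^k)$ [Bh, Theorem 1.1]. So we obtain a morphism
$$\operatorname{Spec}\mathcal O(C)[[x_1,\dots,x_n]]\to X.$$
It factors through the spectrum of a finitely generated subalgebra. Apply approximation for henselian pairs [St, Tag 0AH5]: a solution of polynomial equations in the completion can be approximated to any order in the henselization. We get an affine étale neighbourhood $U$ of $C\times0$ and a morphism $e:U\to X$ with the same first-order part. This morphism is smooth along $C$, and we shrink $U$. $\square$

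**Definition 3.2.** A *thickening of degree $d$* is a triple $(\mathcal O,u,g)$. Here $\mathcal O$ is the semi-local ring of an irreducible normal complex surface at finitely many closed points, $u$ is a nonzero element of its Jacobson radical, and $g:\operatorname{Spec}\mathcal O\to U$ is a morphism. We require:

(i) $\operatorname{Spec}\mathcal O/u$ is connected, and $g$ restricts on it to a finite morphism of generic degree $d$ onto $\operatorname{Spec}B\subset C\subset U$;

(ii) $e\circ g$ maps every non-closed point into $X\setminus Z$.

A *parameter* is an element $t$ of the Jacobson radical which vanishes on no component of $\operatorname{Spec}\mathcal O/u$.

Given a parameter, put $K=\mathbb C(t)$ and $F=\operatorname{Frac}\mathcal O$. The *generic fibre* is the smooth projective $K$-curve $A$ with function field $F$. The ring $\mathcal O[1/t]$ is a Dedekind domain containing $K$, and we regard its spectrum as a subset of $A$. By properness, $e\circ g$ induces a morphism $\bar g:A\to X$.

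**Theorem 3.3.** *For every prime number $\ell$ there is a thickening of degree prime to $\ell$, with a parameter, such that $\bar g(A)\cap Z=\emptyset$.*

The proof rests on two lemmas. The first moves the generic fibre while keeping the curve $u=0$ fixed.

**Lemma 3.4.** *Let $(\mathcal O,u,g)$ be a thickening with parameter $t$. Let $Y$ be a $K$-scheme of finite type, with a morphism $p:Y\to U$ and a smooth $K$-morphism $\psi:Y\to\mathbb P^s_K$, where $s\ge1$. Let $W'\subset\mathbb P^s_K$ be closed of codimension at least two.*

*Suppose that $y\in Y(F)$ satisfies $p(y)=g$, and that the morphism $A\to\mathbb P^s_K$ defined by $\psi(y)$ maps no point of $\operatorname{Spec}\mathcal O[1/t]$ into $W'$.*

*Then there is a thickening $(\mathcal O',u,g')$ of the same degree, with parameter $t$, and a point $y'\in Y(F')$ with $p(y')=g'$, such that the morphism $A'\to\mathbb P^s_K$ defined by $\psi(y')$ misses $W'$.*

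*Proof.* Replace $Y$ by its pull-back to $\mathbb A^{s+1}\setminus0$ and lift $y$. Its image is a vector $a\in F^{s+1}$.

Let $R$ be the henselization of $\mathcal O$ along $(u)$. It is normal and has connected spectrum, so it is a domain. It is a filtered union of semi-local rings $\mathcal O'$, essentially étale over $\mathcal O$, with $\mathcal O'/u=\mathcal O/u$ and $u$ in the Jacobson radical.

*Small perturbations of $a$ lift.* Choose a locally closed subscheme of $Y_F$ through $y$ which is étale over $\mathbb A_F^{s+1}$. Use coordinates $w$ on $\mathbb A^{s+1}_F$ centred at $a$. After shrinking, this subscheme has the form
$$P(w,\theta)=0,\qquad 1+Q_0(w,\theta)\ne0,$$
and generators $x_i$ of $\mathcal O(U)$ restrict to
$$x_i=x_i(y)+\frac{Q_i(w,\theta)}{1+Q_0(w,\theta)} .$$
Here $P$ and the $Q_i$ are polynomials over $F$ vanishing at the origin, and $P_\theta(0,0)=1$.

Let $\delta_0\in\mathcal O$ be a common denominator of their coefficients and of $a$, and put $\delta=u\delta_0$. Take $w\in\delta^{k+2}\mathcal O^{s+1}$ and substitute $\theta=\delta^{k+1}\theta'$. The equation $P=0$ becomes
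$$\theta'+uP_1(\theta')=0,\qquad P_1\in\mathcal O[\theta'].$$
It has a solution in $R$ by the henselian property. At this solution all the $Q_i$ lie in $u\delta^kR$.

We obtain a point $y'$ over $a+w$, defined over some $F'=\operatorname{Frac}\mathcal O'$. Moreover, $g'=p(y')$ is a morphism $\operatorname{Spec}\mathcal O'\to U$ congruent to $g$ modulo $u\delta^k$.

Condition (i) is preserved. The ideal of $Z$, pulled back by $e\circ g$, contains a power of the Jacobson radical. By Nakayama's lemma, (ii) is also preserved when $k$ is large.

*Choice of $w$.* Let $E$ be the finite set of zeros of $\delta$ in $\operatorname{Spec}\mathcal O[1/t]$. For large $k$, the morphisms $A\to\mathbb P^s_K$ defined by $a$ and $a+w$ agree at the points of $E$. These values lie outside $W'$.

Choose a finite-dimensional $\mathbb C$-subspace $\Lambda\subset\delta^{k+2}\mathcal O$, containing $\delta^{k+2}$, such that
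$$\min_{\lambda\in\Lambda}\operatorname{ord}_v\lambda\le\min_j\operatorname{ord}_va_j
\qquad\text{for all closed points }v\in A\setminus E .$$
This is possible. The element $\delta^{k+2}$ suffices except at finitely many points outside $\operatorname{Spec}\mathcal O[1/t]$, and at each of those some element of $\mathcal O$ has a pole.

Near $v\in A\setminus E$, divide $a+w$ by an element of $\Lambda$ of minimal order at $v$. The value of the quotient at a geometric point over $v$ is a surjective affine function of $w\in(\Lambda\otimes_{\mathbb C}\bar K)^{s+1}$. The cone over $W'$, with its vertex included, has codimension at least two. Since $A$ is a curve, the $w$ for which some such value lies in this cone are contained in a proper closed subset. The $\mathbb C$-points of the parameter space are Zariski dense. Hence a general $w\in\Lambda^{s+1}$ has the required property. $\square$

For a field $L\supset\mathbb C$ with a valuation trivial on $\mathbb C$, every $L$-point of $X$ has a centre on $X$. Call the point *good* if its centre lies outside $Z$. If $L$ is algebraically closed, goodness is an open condition in the valuation topology. Indeed, on an affine étale chart of $X\setminus Z$, it asks that finitely many functions take values in the valuation ring.

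**Lemma 3.5.** *Let $F\supset\mathbb C$ be a field, and let $v_1,\dots,v_s$, $s\ge1$, be discrete valuations of $F$ trivial on $\mathbb C$. Let $T$ be the fibre of $X^0\to V^0$ over an $F$-point, let $Z_T$ be the inverse image of $Z$, and let $\sigma\in (T\setminus Z_T)(F)$.*

*Suppose that for each $i$ some point $x_i\in T(\bar F)$, different from $\sigma$, is good for an extension $\bar v_i$ of $v_i$.*

*Then there are an extension $F'/F$ of degree prime to $\ell$ and a morphism $G:\mathbb P^1_{F'}\to T\setminus Z_T$ with $G(\infty)=\sigma$, having the following property. Every extension of a $v_i$ to $F'$ extends to a valuation of $\overline{F'}$ for which some point of $G(\mathbb P^1(\overline{F'}))$ is good.*

*Proof.* By Lemma 2.3, over a finite extension $F_1/F$ there is a very free curve $c:\mathbb P^1_{F_1}\to T\setminus Z_T$ through all the $x_i$, with $c(0)=\sigma$.

Choose a closed point $b\in\mathbb A^1_F\subset\mathbb P^1_F$ with residue field $F_1$. Let $\mathcal S\to\mathbb A^1_F$ be the blow-up of $\mathbb P^1\times\mathbb A^1$ at $(b,0)$. Its fibre $\mathcal S_0$ is $\mathbb P^1_F$ with a copy of $\mathbb P^1_{F_1}$ attached. Define $G_0:\mathcal S_0\to T\setminus Z_T$ to be the constant map $\sigma$ on the first component and $c$ on the second. Then
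$$H^1(\mathcal S_0,G_0^*\Theta_T(-\infty))=0.$$

The morphisms from fibres of $\mathcal S$ to $T\setminus Z_T$ sending $\infty$ to $\sigma$ form an algebraic space [Ar2]. By this vanishing, it is smooth over $\mathbb A^1$ at $G_0$. Hence $G_0$ extends to
$$\mathcal S\times_{\mathbb A^1}M\to T\setminus Z_T,$$
where $(M,m_0)$ is a connected étale neighbourhood of $0$ and $m_0\in M(F)$. We may assume that $m_0$ is the only point over $0$.

Each $x_i$ is the image of a smooth point of $\mathcal S_0$. Therefore, if $m\in M(\bar F)$ is close to $m_0$ for $\bar v_i$, the fibre over $m$ has a point whose image is good for $\bar v_i$.

Let $N$ be large and prime to $\ell$. By Riemann–Roch, the smooth completion of $M$ has a rational function $\phi$ whose divisor of zeros is $Nm_0$. Take $\epsilon\in F^*$ of large order at every $v_i$. By continuity of roots, every geometric point of $\phi^{-1}(\epsilon)$ lies in $M\setminus\{m_0\}$ and is close to $m_0$ for every $\bar v_i$.

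The scheme $\phi^{-1}(\epsilon)$ has degree $N$, so one of its points has a residue field $F'$ of degree prime to $\ell$. Let $G$ be the morphism over that point. Every extension of $v_i$ to $F'$ is induced from $\bar v_i$ by an $F$-embedding $F'\to\bar F$. This proves the last assertion. $\square$

*Proof of Theorem 3.3.*

*Step 1: an initial thickening.* The set $e^{-1}(Z)$ has dimension at most $n-1$ and meets $C$ in a finite set. Consider the projection $U\setminus C\to\mathbb P^{n-1}$. For a general line $L\subset\mathbb A^n$ through $0$, the inverse image of $C\times L$ in $U$ is a smooth surface meeting $e^{-1}(Z)$ in a finite set.

Let $\mathcal O$ be the semi-local ring of this surface at $\Sigma$, let $u$ be a linear coordinate on $L$, and let $g$ be the natural map. This is a thickening of degree one.

The generic point of $u=0$ maps into $X^1$. We can therefore choose a parameter $t$ vanishing on the inverse image of $X\setminus X^1$. Then $e\circ g$ maps $\operatorname{Spec}\mathcal O[1/t]$ into $X^1$.

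*Step 2: moving in the base.* If $r>0$, apply Lemma 3.4 with
$$Y=e^{-1}(X^1)_K,\qquad \psi=\rho\circ f\circ e,\qquad W'=\rho(W)_K.$$
Rename the resulting thickening $(\mathcal O,u,g)$. The morphism $\beta:A\to V$ induced by $f\circ\bar g$ now misses $W$, and it sends the generic point into $V^0$. If $r=0$, this holds already.

*Step 3: a ruled surface over $K$.* Let $v_1,\dots,v_s$ be the points of $A$ mapped into $Z$ by $\bar g$. If there are none, we are done.

Let $T$ be the fibre of $X^0\to V^0$ over the $F$-point given by $\beta$, and let $\sigma\in T(F)$ be given by $\bar g$. By Theorem 2.1(b), $X^\flat\times_VA$ is flat and surjective over $A$. It therefore has a point in a valuation ring of $\bar F$ dominating $\mathcal O_{A,v_i}$. This gives a good point $x_i\in T(\bar F)$. It differs from $\sigma$, which is not good at $v_i$. Thus Lemma 3.5 provides $F'$ and $G$.

Normalize $\mathcal O$ in $F'$. The degrees over $B$ of the connected components of $u=0$ add up to $[F':F]$. Localize at the closed points of a component whose degree is prime to $\ell$. We obtain a thickening $(\mathcal O',u,g')$ of degree prime to $\ell$, with parameter $t$ and generic fibre $A'$.

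Resolve the indeterminacy of $G$ on $A'\times\mathbb P^1$. We get a smooth projective $K$-surface $P$ and morphisms
$$q:P\to A',\qquad G:P\to X,$$
together with a section $\sigma$ of $q$ such that $G\circ\sigma=\bar g'$.

The closed set $G^{-1}(Z)$ misses the generic fibre of $q$. It contains no entire fibre. Over the $v_i$ this follows from Lemma 3.5, and elsewhere the point on $\sigma$ maps outside $Z$.

Over $\bar K$, the curves in $G^{-1}(Z)$ therefore have negative definite intersection matrix. Every effective divisor $E$ supported on them satisfies $H^1(E,\mathcal O_E)=0$, since $R^1q_*\mathcal O_E$ is a quotient of $R^1q_*\mathcal O_P=0$. In particular, $p_a(E)\le0$ for $E\neq0$. By Artin's criterion [Ar1, Theorem 2.3], these two conditions imply that the curves can be contracted to points on a projective surface.

The contraction descends to $K$. We obtain a birational morphism $P\to\bar P$ to a projective surface, and a finite set $\bar W\subset\bar P$ whose inverse image is exactly $G^{-1}(Z)$.

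*Step 4: moving in the ruled surface.* Take a high power of an ample line bundle on $\bar P$. Let $s_1,s_2$ be general sections vanishing on $\bar W$, and let $s_0$ be a general section. They define a morphism
$$\psi=(s_0:s_1:s_2):P\to\mathbb P^2_K$$
which is étale at the generic point of $\sigma$. For $o=(1:0:0)$, we have
$$G^{-1}(Z)\subset\psi^{-1}(o),\qquad \sigma(A')\cap\psi^{-1}(o)\subset G^{-1}(Z).$$
By the second inclusion and condition (ii), $\psi\circ\sigma$ maps no point of $\operatorname{Spec}\mathcal O'[1/t]$ to $o$.

Let $P^\circ\subset P$ be the étale locus of $\psi$. The scheme $Y=P^\circ\times_XU$ is smooth over $\mathbb P^2_K$, because $e$ is smooth. Apply Lemma 3.4 with $y=(\sigma,g')$ and $W'=\{o\}$. The generic fibre of the new thickening maps to $X$ through $P\setminus\psi^{-1}(o)$. By the first inclusion, it misses $Z$. $\square$

## 4. The moving lemma, complete curves and examples

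We first turn a thickening into a linear system.

**Proposition 4.1.** *In the situation of §3, the following hold.*

(a) *The cycle $\gamma_*[\bar C]$ is rationally equivalent to an integral combination of irreducible complete curves which miss $Z$ and meet $X^1$.*

(b) *There is a morphism from an irreducible complete curve to $X\setminus Z$ whose image contains $\gamma(\Sigma)\setminus Z$.*

*Proof.* Fix a prime $\ell$, and take a thickening of degree $d$ as in Theorem 3.3. Choose a normal projective surface $S$ whose semi-local ring at a finite set $\Sigma'$ is $\mathcal O$. After modifications outside $\Sigma'$, we may assume that $S\setminus\Sigma'$ is smooth and that $t$ and $e\circ g$ extend to morphisms
$$t:S\to\mathbb P^1,\qquad G:S\to X.$$

Let $\Gamma$ be the closure, with multiplicities, of the divisor $u=0$ of $\operatorname{Spec}\mathcal O$. It is an effective Cartier divisor. Its components dominate $\mathbb P^1$, and
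$$G_*[\Gamma]=d\,\gamma_*[\bar C].$$
A general fibre $A_0$ of $t$ misses $G^{-1}(Z)$.

Since $\mathcal O/u$ is finite over $B$, every branch of $\Gamma$ over a point of $\Sigma$ is centred in $\Sigma'$. Hence $\Gamma\cap G^{-1}(Z)\subset\Sigma'$. By condition (ii), no curve in $G^{-1}(Z)$ passes through $\Sigma'$. Consequently, every curve in $G^{-1}(Z)$ is disjoint from $\Gamma\cup A_0$.

Put $L=\Gamma+mA_0$ with $m$ large. Then $L$ has positive degree on each component of $\Gamma$. It also has positive degree on each component of $A_0$, because $\Gamma$ meets every fibre of the Stein factorization of $t$. Thus $\mathcal O_L(L)$ is ample.

By [Ha1, III.4.2], there is a birational morphism $\Phi:S\to\bar S$ to a projective surface which is an isomorphism near $L$ and maps $L$ to an ample Cartier divisor. It contracts every curve disjoint from $L$. Hence $\Phi(G^{-1}(Z))$ is finite.

(a) For each large $j$, let $B_j$ be the pull-back of a general member of $|j\Phi(L)|$. It misses $G^{-1}(Z)$, and
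$$\Gamma\sim B_{j+1}-B_j-mA_0 .$$
Every component on the right meets the nonempty open set $G^{-1}(X^1)$.

Let $Q$ be the quotient of $CH_1(X)$ by the subgroup generated by the curves described in (a). Pushing forward the displayed relation shows that the class of $\gamma_*[\bar C]$ in $Q$ is killed by $d$. Its order is therefore finite and prime to $\ell$. Since $\ell$ is arbitrary, the class is zero.

(b) Each point of $\gamma(\Sigma)\setminus Z$ is the image of a point of $\Sigma'$. As $\Phi$ is an isomorphism near $\Gamma$, the images of these points in $\bar S$ lie outside $\Phi(G^{-1}(Z))$. A general hypersurface section of large degree through them is irreducible and misses that finite set. Restrict $G$ to its strict transform. $\square$

**Theorem 4.2** (Moving lemma). *Let $X$ be a smooth complex variety or, more generally, a smooth space. Let $Z_1,\dots,Z_m$ be irreducible closed subsets. Then every one-cycle on $X$ is rationally equivalent to a one-cycle whose components meet all the $Z_i$ properly.*

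*Proof.* We may assume $\dim X\ge2$ and $Z_i\ne X$. By Nagata compactification [CLO] and resolution of singularities, we may also assume that $X$ is proper.

Let $Z$ be the union of the $Z_i$ of codimension at least two. Choose $X^1$ as in §3, disjoint from all the $Z_i$.

Let $X'\to X$ be a composite of blow-ups with smooth centres such that $X'$ is projective. Every irreducible curve in $X$ is the birational image of a curve in $X'$, since the fibres of each blow-up are projective spaces over the residue fields. The classical moving lemma on $X'$ now shows that $CH_1(X)$ is generated by curves meeting $X^1$. Apply Proposition 4.1(a) to their normalizations. $\square$

**Theorem 4.3.** *Let $X$ be a smooth proper space of dimension at least two, and let $Z\subset X$ be closed of codimension at least two. Then every finite set of closed points of $X\setminus Z$ lies on an irreducible complete curve disjoint from $Z$.*

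*Proof.* Enlarge the set so that it has at least two points and meets $X^1$. A projective modification of $X$ contains an irreducible curve through lifts of these points. Let $\bar C$ be its normalization. Choose $\Sigma$ to contain the inverse images of the given points and of $Z$. Apply Proposition 4.1(b). $\square$

Taking $Z$ to be a point gives Kollár's conjecture.

**Corollary 4.4.** *A Moishezon manifold of dimension at least two has no point through which every compact curve passes.*

The restriction to one-cycles in Theorem 4.2 is necessary.

**Example 4.5.** Hironaka's smooth complete threefold $H$ contains irreducible curves $l,l'$ such that $l+l'$ is numerically trivial [Ha2, Appendix B, 3.4.1]. Choose $x\in l$ and $x'\in l'$. A prime divisor missing both points has nonnegative degree on $l$ and on $l'$, hence degree zero on both.

Since $H$ is a scheme, an affine chart provides a prime divisor $D$ which meets $l$ without containing it. Then $D\cdot l>0$. Thus $D$ is not rationally equivalent to a divisor supported away from $\{x,x'\}$.

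Let $2\le k\le n-1$, and put
$$X=H\times\mathbb P^{n-3},\qquad Z=\{x,x'\}\times\mathbb P^{n-3},\qquad \alpha=[D\times\mathbb P^{k-2}].$$
Suppose that $\alpha$ is rationally equivalent to a cycle $\alpha'$ meeting $Z$ properly, that is, in dimension at most $k-3$. For a general linear subspace $\Lambda\subset\mathbb P^{n-3}$ of codimension $k-2$, the cycle $\alpha'\cdot(H\times\Lambda)$ misses $Z$. Its push-forward to $H$ is equivalent to $D$ and misses $x$ and $x'$, a contradiction. Hence $(1_k)$ fails on the smooth complete variety $X$.

Smoothness cannot be replaced by normality in Theorem 4.3.

**Example 4.6.** Blow up ten very general points of a smooth plane cubic. The strict transform of the cubic has self-intersection $-1$ and meets every other curve [Ha2, V.5.7.3]. Contracting it gives a normal proper algebraic space [Ar2] in which all curves pass through one point.
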